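\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathptmx,a4wide,theorem}
\usepackage[T1]{fontenc}

\title{\sc On the states accessible from a homogeneous equilibrium of the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\normalfont}\newtheorem{example}[theorem]{Example}}
\newenvironment{proof}{\par\addvspace\baselineskip\noindent{\sc Proof:}\quad}{\hfill$\Box$\par\addvspace\baselineskip}
\newenvironment{proofof}[1]{\par\addvspace\baselineskip\noindent{\sc Proof of #1:}\quad}{\hfill$\Box$\par\addvspace\baselineskip}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\JJ{\mathbf{J}}
\newcommand\cA{\mathcal{A}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\jb[1]{\langle #1\rangle}
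\newcommand\eps{\varepsilon}
\newcommand\dv{\operatorname{div}}
\newcommand\av{\operatorname{av}}

\begin{document}
\maketitle

\begin{abstract}
The energy-momentum method confines the motions near a relative equilibrium to a neighbourhood of a level set of the conserved quantities. We show that between homogeneous equilibria of the Vlasov--Poisson system on the 3-torus there is no other constraint. Arbitrarily small perturbations of $f_0$ can relax arbitrarily close to $f_1$ if and only if $f_1$ is a mixing of $f_0$ with the same momentum and no more energy. If $f_1$ is a rearrangement of $f_0$, the approach is in $L^1$ on phase space, without coarse-graining. In particular Gardner's ground state is always accessible.
\end{abstract}

\paragraph{Introduction}
The usual way to prove that a relative equilibrium is stable is to trap the nearby motions using conserved quantities. This is the idea behind extremal relative equilibria \cite{Mo97}. It also underlies the criterion of Montaldi and Rodr\'iguez-Olmos \cite{MRO}, who improved on \cite{LS98,OR99} by showing that, at a point with continuous isotropy, the Hessian of $h-\JJ_\xi$ need only be definite on the symplectic slice for one of the many velocities $\xi$. When there is no such trap the method is silent. One would then like to know where the nearby motions do go, and above all whether they can go wherever the conservation laws allow. Extra integrals, or KAM tori in low dimensions, show that this can fail.

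A classical family of examples is provided by the spatially homogeneous states of a collisionless plasma. They are fixed by all translations, so every $\xi\in\RR^3$ is a velocity. The energy-Casimir form of the method shows that decreasing functions of $|v-\xi|$ are stable \cite{Ga63,HMRW,MP86}. For other states it gives only Gardner's bound on the energy that could be released \cite{Ga63,He17}. Morrison and Pfirsch \cite{MP89} found that such states have modes of negative energy even when linearly stable, and these are conjectured to cause instability. Lynden-Bell's theory of relaxation \cite{LB67} assumes much more, namely that the states permitted by the conservation laws can be reached. On the other hand, small analytic or Gevrey perturbations of a linearly stable state are damped and remain close to it \cite{MV11,BMM}. At lower regularity there are small undamped waves \cite{LZ11}, nearby linearly unstable equilibria \cite{HM11} and chains of echoes \cite{Be21,Luo}, but these results do not say which distant states can be reached. The closest global result seems to be Shnirelman's \cite{Sh99}, in which parallel flows of an ideal fluid with equal energy and momentum are connected by means of a small external force.

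The purpose of this paper is to determine exactly which homogeneous states are accessible from a given one, with no external force. They are all those that energy, momentum and the Casimir functions allow. No smoothness, genericity or linear instability is assumed. An example at the end shows a linearly stable Gaussian turning into a rotated copy of itself.

The solutions are built as a chain of transitions, in the spirit of Arnold \cite{Ar64}. Plasma echoes \cite{GOM} are used to recover fluctuations that have been phase mixed, so that they can be used many times. The use of auxiliary fields, and of quadratic interactions to reach modes that cannot be steered directly, is borrowed from control theory \cite{Gl03,AS05}. The one deep result we quote is nonlinear Landau damping. Our perturbations are smooth, but are small only in integral norms. We obtain no bound on the time taken, and we do not treat inhomogeneous equilibria.

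\paragraph{Setup and background}
Let $\TT^3=\RR^3/2\pi\ZZ^3$, with total measure 1. For a function $f(x,v)$ on $\TT^3\times\RR^3$ we write $\bar f(v)$ for its mean over $x$, and call $\tilde f=f-\bar f$ its \emph{wave}. Its \emph{modes} are the lattice vectors occurring in its Fourier series in $x$. The Vlasov--Poisson system is
\begin{gather}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\label{eq:V}\\
E=\nabla\Delta^{-1}\rho[f],\qquad \rho[f]=\textstyle\int\tilde f\,dv.\label{eq:P}
\end{gather}
Put $\jb v=(1+|v|^2)^{1/2}$ and $\|f\|=\sup\jb v^6|f|$. By a solution we mean a classical one all of whose $(x,v)$-derivatives have finite norm, locally uniformly in time. By the standard local theory such solutions, of either sign, are determined by their data and continue as long as $E$ stays bounded. They conserve the energy and momentum
\[h=\tfrac12\textstyle\iint|v|^2f+\tfrac12\int|E|^2,\qquad \JJ=\iint vf,\]
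and the distribution of the values of $f$.

A \emph{homogeneous equilibrium} is a bounded measurable function $f_0(v)\geq0$ with finite mass and energy. We say $f_1$ is a \emph{mixing} of $f_0$, and write $f_1\prec f_0$, if
\[\textstyle\int f_1=\int f_0\qquad\text{and}\qquad\int(f_1-\lambda)_+\leq\int(f_0-\lambda)_+\quad\text{for all }\lambda>0.\]
If equality holds for all $\lambda$ then $f_1$ is a \emph{rearrangement} of $f_0$. We say $f_1$ is \emph{accessible} from $f_0$ if there are uniformly bounded solutions $f^k\geq0$ and times $t_k\geq0$ with
\[\textstyle\iint\jb v^2|f^k(0)-f_0|\to0,\qquad\int|\bar f^k(t_k)-f_1|\to0.\]

We use Landau damping only in one dimension, with variables $(y,u)\in\RR/2\pi\ZZ\times\RR$ and a factor $\kappa>0$ in Poisson's equation. Call $F(u)$ \emph{admissible} if $\hat F(\eta)=\int Fe^{-i\eta u}du$ and its derivative lie in an exponentially weighted $L^2$ space, and
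\begin{equation}\label{eq:weak}
\textstyle\kappa\int_0^\infty\eta\,|\hat F(\eta)|\,d\eta<1.
\end{equation}
This implies condition (L) of \cite{BMM}, and the analytic case of \cite[Theorem 1]{BMM} (see also \cite{MV11}) gives the following. Suppose $\phi(y,u)$ has mean zero, and the Fourier transforms of $\phi$ and $u\phi$ lie in an exponentially weighted $L^2$ space. Then for small $b$ the solution with data $F+b\phi$ is global, and $|\rho_n(t)|\leq Cb\,e^{-\lambda|n|(1+t)}$ for some $\lambda>0$. In the coordinates $(y-tu,u)$ it converges to $F+\phi_\infty$, where $\hat\phi_\infty=O(b)$ in an exponentially weighted $L^2$ space.

\paragraph{Main result}
The conservation laws place three restrictions on an accessible state, and we show there are no others.

\begin{theorem}\label{thm:main}
Let $f_0$ and $f_1$ be homogeneous equilibria. Then $f_1$ is accessible from $f_0$ if and only if
\begin{equation}\label{eq:cond}
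f_1\prec f_0,\qquad \JJ(f_1)=\JJ(f_0),\qquad h(f_1)\leq h(f_0).
\end{equation}
In that case the solutions can be chosen to exist for all $t\geq0$, with $\sup_{t,x}|E^k|\to0$ and $E^k=0$ for $t\geq t_k$. If moreover $f_1$ is a rearrangement of $f_0$, then
\[\sup_{t\geq t_k}\textstyle\iint|f^k(t)-f_1|\to0.\]
\end{theorem}

Let $f_0^*$ be the symmetric decreasing rearrangement of $f_0\neq0$, and $\xi$ the mean velocity of $f_0$. Gardner's ground state $f_0^*(v-\xi)$ minimizes $h-\JJ_\xi$ among rearrangements, so it satisfies (\ref{eq:cond}) and is always accessible. The surplus energy is carried by a vanishing fraction of the particles. If instead $f_1$ is a rearrangement with the same energy and momentum, conservation of energy upgrades the last limit to one with weight $\jb v^2$. So no conserved quantity that is continuous under bounded convergence in this norm can distinguish $f_0$ from $f_1$.

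The proof needs some terminology. A smooth function $G(x,v)$ is \emph{tame} if $\|(v\cdot\nabla_x)^j\partial^\alpha G\|<\infty$ for all $j$ and $\alpha$. The free motion $G(x-(t-\tau)v,v)$ is said to have \emph{profile} $G$, referred to the time $\tau$. Fix $\delta_0>0$ and a tame $f_*$ whose free motion has $\rho=0$ for $t\geq0$; both are chosen below. A tame profile is \emph{attainable}, with \emph{cost} $\delta$ and \emph{length} $L$, if there is a solution on $[0,\infty)$ which is eventually a free motion with that profile and with $E=0$, and which satisfies
\[\|f(0)-f_*\|\leq\delta,\qquad\textstyle\int\sup_x|E|\,dt\leq L,\qquad\sup|E|<\delta_0.\]
A profile has \emph{type} $e\in\ZZ^3\setminus\{0\}$ if its modes parallel to $e$ are multiples of $e$. These modes, including zero, form its \emph{longitudinal part} $g(y,v)$, where $y=e\cdot x$.

Given values $0=\lambda_0<\lambda_1<\dots<\lambda_I$, a \emph{concentration} is a family of functions $c_i(v)\geq0$ with $\sum c_i=1$ and $c_0=1$ for large $v$. Its momentum and energy are those of $\sum\lambda_ic_i$. We say $g$, or a profile with longitudinal part $g$, is \emph{$\eps$-close} to $c$ if there are continuous weights $w_i(y,v)\geq0$, with $\sum w_i=1$ and $w_0=1$ for large $v$, such that
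\[|\bar w_i-c_i|+\overline{w_i|g-\lambda_i|}\leq\eps\jb v^{-4}.\]
Thus $g(\cdot,v)$ takes roughly the value $\lambda_i$ on a proportion $c_i(v)$ of the circle. The dynamics enters through the following lemma, which is proved at the end of the paper. Here $B_R$ is the open ball of radius $R$ in velocity space.

\begin{lemma}\label{lem:transport}
Let $c$ be a smooth concentration with all $c_i\geq\gamma>0$ on $B_{R+5}$, and let $\hat e$ be a unit vector. Let $j_i\in C_c^\infty(B_R)$ have $C^1$ norms less than $\gamma/20$. Suppose that $\sum j_i=0$ and that $\sum\lambda_ij_i$ has integral zero over every plane orthogonal to $\hat e$. Then there are $C$ and $\eps_0$, independent of $f_*$ and $\delta_0$, with the following property. If $\eps<\eps_0$ and some attainable profile of cost less than $\delta_0$ is $\eps$-close to $c$, then another such profile is $C\eps$-close to $c+\hat e\cdot\nabla j$.
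\end{lemma}

\begin{proofof}{Theorem \ref{thm:main}}
We first check that (\ref{eq:cond}) is necessary. We then replace $f_0$ and $f_1$ by concentrations with identical invariants, and finally join these using Lemma \ref{lem:transport}.

\medskip
(1) The initial densities $\rho[f^k(0)]$ tend to zero in $L^1$ and are bounded in $L^{5/3}$. They therefore tend to zero in $L^{6/5}$, so the initial field energy tends to zero. The energy inequality now follows from Fatou's lemma. Mass and momentum pass to the limit because the energy is bounded, and $f_1\prec f_0$ follows from Jensen's inequality.

\medskip
(2) Assume (\ref{eq:cond}), with $f_0\neq0$, and let $r\to\infty$. Approximate $f_0$ to within $o(r^{-2})$ in $L^1$ by a function $f'$ supported in $B_r$ and taking finitely many values $\lambda_i\in[0,\sup f_0]$. If $|\phi|\leq1$, apply the Hardy--Littlewood inequality to $\phi+1$ and use $f_1\prec f_0$. This shows that $\int_{B_r}\phi f_1$ exceeds the supremum of $\int\phi f''$, over rearrangements $f''$ of $f'$ within $B_r$, by at most $o(r^{-2})$. By the Hahn--Banach theorem, $f_1$ is within $o(r^{-2})$ in $L^1$ of a convex combination of such rearrangements. The level sets of $f'$ define a concentration $c^0$, and the corresponding combination of level sets defines $c^1$. We have $\int(c_i^1-c_i^0)=0$. The momentum of $c^0$ exceeds that of $c^1$ by a vector $p=o(1/r)$, and the energy of $c^1$ is at most that of $c^0$ plus $o(1)$.

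Choose a positive $\mu=o(r^{-2})$ with $\mu\geq|p|/r$. Add a mass $\mu$ of the value $\lambda_I$ to both concentrations, spread evenly over two unit balls. Their centres are $\pm z^0$ for $c^0$ and $p/\mu\pm z^1$ for $c^1$, where $|z^0|=|z^1|=3r$. The momenta now agree. Increase $|z^0|$ or $|z^1|$ until the energies agree; the energy added to $c^0$ remains $o(1)$. Next convolve both with a narrow even mollifier, and choose $R$ so that $c^1-c^0$ is supported in $B_R$. Finally mix both with a very small multiple of one smooth concentration which is positive on $\bar B_{R+5}$.

The invariants of $c^0$ and $c^1$ still agree, and now $c^0_i,c^1_i\geq2\gamma$ on $B_{R+5}$ for some $\gamma>0$. Moreover
\begin{equation}\label{eq:approx}
\textstyle\int\jb v^2\sum c_i^0|\lambda_i-f_0|\qquad\text{and}\qquad\int|\sum\lambda_ic^1_i-f_1|
\end{equation}
are as small as we wish.

\medskip
(3) We claim that $c^1-c^0$ is a uniform limit of finite sums of terms $\hat e\cdot\nabla j$, with $j$ as in Lemma \ref{lem:transport} apart from its size. The component $i=0$ is determined by the others, so let $\mu_1,\dots,\mu_I$ be measures on $B_R$ annihilating all such terms. Taking $\sum\lambda_ij_i=0$ shows that $\mu_i=\lambda_i\phi+\text{const}$ for one distribution $\phi$. Taking $j$ to be a derivative in a direction $\hat e'\perp\hat e$ shows that $\partial_{\hat e}\partial_{\hat e'}\phi=0$. The Hessian of $\phi$ is therefore scalar, so $\phi$ is a combination of $1$, $v$ and $|v|^2$. Hence the $\mu_i$ annihilate $c^1-c^0$, and the claim follows.

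Fix such a sum, divide each term into many equal parts, and add the parts to $c^0$ in rotation. The intermediate concentrations stay near the segment from $c^0$ to $c^1$, so Lemma \ref{lem:transport} applies at each of these finitely many steps.

It remains to choose $f_*$. Divide the circle $y=x_1$ into consecutive arcs of proportions $c_i^0(v)$, and let the $w_i$ be their indicator functions, mollified in $y$. Take the profile $\sum\lambda_iw_i+2\delta_0\jb v^{-6}$ and change it by less than $\delta_0$ in norm, so that its wave is a Schwartz function with bounded frequencies in $v_1$. Its free motion has $\rho=0$ after some time, and we let $f_*$ be the state at that time. Then $f_*\geq\delta_0\jb v^{-6}$, and $f_*$ is attainable with cost 0. If the mollifier is narrow and $\delta_0$ is small, it is $\eps$-close to $c^0$ for any given $\eps$.

Lemma \ref{lem:transport} now gives a solution with $\|f(0)-f_*\|<\delta_0$, which is therefore positive. Its field is less than $\delta_0$ and eventually zero, and its final mean is as close as we wish to $\sum\lambda_ic_i^1$ in $L^1$. With (\ref{eq:approx}) this proves accessibility.

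If $f_1$ is a rearrangement of $f_0$, then for $t\geq t_k$ the $L^2$ norms of $f^k(t)$ and $\bar f^k(t)$ are constant in $t$ and have the same limit. So $\tilde f^k(t)\to0$ in $L^2$, and hence in $L^1$ as the energy is bounded.
\end{proofof}

\paragraph{Approximate and exact solutions}
The next three lemmas hold on any flat torus, and with any positive constant factor in $\rho$. If $f$ solves (\ref{eq:V}) for a given gradient field $E$, we call $\rho[f]-\dv E$ the \emph{residual}. A \emph{pulse} is a gradient field which is a Schwartz function of $(t,x)$. It has a scattering map $\Psi$: a solution of (\ref{eq:V}) with profile $G$ at $t=-\infty$ has profile $G\circ\Psi^{-1}$ at $t=+\infty$. We write $\Gamma=\nabla_v+t\nabla_x$, and often use the identity
\begin{equation}\label{eq:Gamma}
\textstyle\int\Gamma^\alpha f\,dv=(t\nabla_x)^\alpha\int f\,dv.
\end{equation}

\begin{lemma}\label{lem:pulse}
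For a pulse $E$ and a tame incoming profile $G$, the outgoing profile is tame, $\rho[f]$ is Schwartz, and all derivatives of $\Psi-\mathrm{id}$ are bounded. These objects have Taylor expansions in $E$, and each seminorm of them or of a remainder is controlled by finitely many seminorms of $E$ and $G$. If $E$ depends on $x$ only through $x_1$ and is $O(b)$, then $\Psi$ changes $v_1$ by $O(b\jb{v_1}^{-j})$ for every $j$. Finally, there is a continuous linear map $\cW$ taking each Schwartz function $r(t,x)$ of mean zero to a Schwartz profile, with the same modes, whose free motion has density $r$.
\end{lemma}

\begin{proof}
In the coordinates $(x-tv,v)$ the characteristics follow a vector field whose derivatives decay rapidly in time, which gives the bounds on $\Psi$. The operators $\partial_t$, $\nabla_x$ and $\Gamma$ commute with free transport. Their commutators with $E\cdot\nabla_v=E\cdot(\Gamma-t\nabla_x)$ are combinations of $\nabla_x$ and $\Gamma$ with Schwartz coefficients. By Gronwall's inequality any product of them applied to $f$ is bounded in norm, uniformly in $t$. As $t\to\pm\infty$ the operator $\partial_t$ becomes $-v\cdot\nabla_x$, which gives tameness, while (\ref{eq:Gamma}) gives the decay of $\rho$. Iterating Duhamel's formula gives the expansions.

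In the one-dimensional case apply the same argument, without weights, to $f-v_1$, where $f$ has incoming profile $v_1$. It shows that $z=v_1\circ\Psi^{-1}-v_1$ satisfies $(v_1\partial_{x_1})^jz=O(b)$. Since $\Psi$ is exact symplectic, $z$ vanishes somewhere on each circle $v_1=\text{const}$, and the bound follows.

For the last statement let $r_l$ be the Fourier coefficients of $r$, and put
\[\cW r=\sum_{l\neq0}\frac{|l|}{2\pi}\,e^{il\cdot x}\,e^{-\pi|v_l^\perp|^2}\int r_l(t)e^{itl\cdot v}dt,\]
where $v_l^\perp$ is the component of $v$ orthogonal to $l$.
\end{proof}

\begin{lemma}\label{lem:back}
Let $f$ be a solution on $[0,t_0]$ with $\int\sup_x|E|\,dt\leq L$. Let $\phi_k$ be smooth data tending weakly to zero, with $\limsup\|\phi_k\|\leq d$. For large $k$ the solution with $f_k(t_0)=f(t_0)+\phi_k$ exists on $[0,t_0]$. Moreover $E_k\to E$ uniformly, and $\limsup\|f_k(0)-f(0)\|\leq(1+L)^6d$.
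\end{lemma}

\begin{proof}
Work backwards from $t_0$, for as long as $|E_k-E|\leq1$. There $\|f_k\|$ is bounded, and so are the densities and currents. The $E_k$ are therefore equicontinuous and uniformly log-Lipschitz in $x$. Along a subsequence they converge uniformly to some $E'$, and their flows converge uniformly too. So $f_k$ converges weakly to a solution $f'$ with field $E'$ and $f'(t_0)=f(t_0)$. The difference $f'-f$ is transported with source $(E-E')\cdot\nabla_vf$, and $|E'-E|\leq C\|f'-f\|$. Hence $f'=f$, which proves existence and convergence. The last estimate holds because velocities change by at most $L+o(1)$.
\end{proof}

In particular, we may truncate the Fourier series of an attainable profile, or convolve its mean with a narrow Gaussian, with an arbitrarily small increase in cost and length. Neither operation creates any density.

The next lemma turns approximate solutions into exact ones. It uses the third dimension in place of any stability assumption.

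\begin{lemma}\label{lem:shadow}
Let $\Pi$ be a plane spanned by lattice vectors, let $t_0$ be fixed, and let $t_1=3T\to\infty$. Let $E^a$ be smooth gradient fields of bounded length, supported in $t_0+1\leq t\leq t_1-1$, with all modes in $\Pi$. Let $f^a$ solve (\ref{eq:V}) with this field and have its modes within a bounded distance of $\Pi$. Suppose that on $[t_0-1,t_1]$ each of the following is bounded by a power of $T$: each derivative of $E^a$, each $(x,v)$-derivative of its flow, and the norm of each $(t,x,v)$-derivative of $f^a$. Suppose also that the residual vanishes for $t\geq t_1$ and is $O(T^{-N})$ in $C^1$ on $[t_0,t_1]$ for every $N$.

Then for large $T$ there is a solution on $[t_0,\infty)$ with $E=0$ for $t\geq t_1$ and
\[\|f(t_0)-f^a(t_0)\|+\sup|E-E^a|=O(T^{-2}),\]
such that $f(t_1)-f^a(t_1)$ is Schwartz and has no modes in $\Pi$.
\end{lemma}

\begin{proof}
Let $n$ be a unit normal to $\Pi$, put $w=n\cdot v$, and denote projection to $\Pi$ by a prime. Call a function \emph{planar} if all its modes are in $\Pi$, and \emph{transverse} if none are. We take $M$ to be a high power of $T$, and then $\eps$ a high power of $1/M$. The exponents $C$ below do not depend on these choices. All the changes we make to $E^a$ are then too small to affect the bounds we use on the flow.

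\medskip
(1) Let $Q(t,x,v')$ be smooth and transverse, compactly supported in $(t,v')$, and zero for $t\geq t_1$. Write $Q=\sum Q_\lambda$ with $n\cdot\nabla_xQ_\lambda=i\lambda Q_\lambda$; the values $\lambda\neq0$ form a discrete set. With $U(t,s)$ the propagator of $\mathcal L=\partial_t+v'\cdot\nabla_x+E^a\cdot\nabla_{v'}$, put
\[\cT Q=\sum_\lambda\frac{|\lambda|}{2\pi}\int e^{-i\lambda w(t-s)}\,U(t,s)Q_\lambda(s)\,ds.\]
This solves (\ref{eq:V}) with field $E^a$, and Fourier inversion gives $\int\cT Q\,dw=Q$ at all times. Integrating by parts in $s$ shows that it is Schwartz, with each seminorm bounded by $T^C$ times a $C^k$ norm of $Q$. So any transverse density can be produced exactly, by a wave with no density after $t_1$. We need such identities only for $t\geq t_0$, and always cut $Q$ off before that time.

\medskip
(2) To produce planar densities we add a field $\eps\hat E$, where
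\[\hat E=\psi(t)\big(p_1\cos(p_1\cdot x)+p_2\cos(p_2\cdot x)\big).\]
Here $\psi$ is a cut-off at scale $1/M$, equal to 1 for $t\leq t_1-1/M$ and to 0 for $t\geq t_1$. The $p_i$ are lattice vectors with $p_1',p_2'$ independent. The numbers $|n\cdot p_i|$ are distinct, and exceed $|n\cdot l|$ for all modes $l$ of $f^a$.

Let $r$ be smooth, planar, of mean zero, and zero for $t\geq t_1-1/M$. We can find a vector $j$ and a symmetric tensor $P$ in $\Pi$, also planar and zero for those times, with
\[\partial_tr+\dv j=0,\qquad\partial_tj+\dv P=rE^a.\]
Indeed, take $j=-\nabla\Delta^{-1}\partial_tr-\int_t^\infty\overline{rE^a}$ and $P=\nabla z+\nabla z^{T}-(\dv z)\,\mathrm{id}_\Pi$, where $\Delta z=rE^a-\partial_tj$. Using fixed bump functions of $v'$, form $\phi(t,x,v')$ with moments $r$, $j$ and $P$. The moments of $\mathcal L\phi$ of orders 0 and 1 vanish. Hence
\[\mathcal L\phi=-\tfrac12\dv_{v'}(p_1'Q_1+p_2'Q_2),\]
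where the $Q_i$ are planar, compactly supported in $v'$, and satisfy $\int Q_i\,dv'=0$.

The wave $\phi_0=\cT\big(\sum Q_i\cos(p_i\cdot x)\big)$ has no density. In the field $E^a+\eps\hat E$, the solution with the same data at $t_1$ is $\phi_0+\eps\phi_1+O(\eps^2)$, where $\phi_1$ has source $-\hat E\cdot\nabla_v\phi_0$. The planar part of $\int\phi_1\,dw$ satisfies the same equation and final condition as $\phi$. So the planar part of $\rho[\phi_1]$ is $r$, and its transverse part can be adjusted at will by (1).

Dividing $\phi_0$ by $\eps$, we obtain a linear map $\mathcal C$ from smooth densities $r$ of mean zero, planar or not, which vanish for $t\geq t_1-1/M$, to transverse data at $t_1$. These data have no density afterwards and are of size $\eps^{-1}M^C|r|_{C^k}$. In the field $E^a+\eps\hat E$ their density differs from $r$ by at most $\eps M^C|r|_{C^k}$ in the Lipschitz norm on $[t_0,t_1]\times\TT^3$.

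By the choice of the $p_i$, the change in the residual of $f^a$ caused by $\eps\hat E$ is transverse to first order in $\eps$. We cancel it using (1). This gives data $f^b$ at $t_1$ whose residual is $O(\eps^2M^C)$ in the Lipschitz norm.

\medskip
(3) Let $\mathcal B$ be the set of $\varrho(t,x)$ of mean zero, vanishing at $t_1$, with $C^{1/2}$ norm at most $\eps^{3/2}$. Solve (\ref{eq:V}) with field $E^a+\eps\hat E+\nabla\Delta^{-1}\varrho$ and data $f^b+\zeta$ at $t_1$, and put
\[\mathcal R(\varrho,\zeta)=\rho[f]-\dv(E^a+\eps\hat E).\]
We need $\mathcal R(\varrho,\zeta)=\varrho$. The extra field is $O(\eps^{3/2})$ in $C^1_x$. By Duhamel's formula and the continuity equation, $r=\mathcal R(\varrho,0)$ has Lipschitz norm at most $T^C\eps^{3/2}$. It vanishes at $t_1$, and we extend it to be constant in time outside $[t_0,t_1]$.

Let $\mathcal S$ be a mollifier at scale $1/M$ which averages over the times $[t+1/M,\,t+2/M]$, and put $\zeta=-\mathcal C\mathcal Sr$. This has size $\eps^{1/2}M^C$, and
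\[\mathcal R(\varrho,\zeta)=r-\mathcal Sr+O(\eps^2M^C)\]
in the Lipschitz norm. The $C^{1/2}$ norm of $r-\mathcal Sr$ is at most $M^{-1/2}T^C\eps^{3/2}$. So $\varrho\mapsto\mathcal R(\varrho,\zeta)$ is a continuous map of $\mathcal B$ into a compact subset of itself. Schauder's theorem gives a fixed point. The resulting solution is smooth because its data at $t_1$ are.
\end{proof}

\paragraph{Bursts and echoes}
Now fix a type $e$. Rotate, and rescale $t$ and $x$ by $|e|$, so that $e=(1,0,0)$. Poisson's equation acquires the factor $\kappa=|e|^{-2}$, which we absorb into $\rho$. Write $y=x_1$ and $v=(u,v_\perp)$. The \emph{marginal} of a longitudinal function is $[g]=\int g\,dv_\perp$; for functions of $(y,u)$ the norm $\|\cdot\|$ uses the weight $\jb u^6$. In a longitudinal field the marginal obeys the one-dimensional equation, and it determines the density. A \emph{burst} is a longitudinal pulse together with the marginal $F$ of a tame incoming profile for which the residual is zero. We only use bursts small enough to respect the bound on $\sup|E|$.

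\begin{lemma}\label{lem:burst}
Let $F_0(u)$ be an admissible marginal of a tame profile. Let $k(y)$ be an odd trigonometric polynomial, and let $H(u)$ be real with $\hat H\in C_c^\infty$. For small $b$ there are two bursts. The first takes the mean of the marginal from $F_0$ to an admissible function $F_0+O(b)$, and the second takes it exactly back. For each of them,
\[\Psi(y,u)=\big(y+O(b),\ u+bH(u)k(y)+O(b^2)\big)\ \text{ in }C^1,\qquad\|\tilde F-bHW\|=O(b^2),\]
where $W(y,u)$ is a bounded smooth wave independent of $H$. The pulses are $bE_1+O(b^2)$, with $E_1$ depending continuously on $H$ in the Schwartz topology.
\end{lemma}

\begin{proof}
Define $E_1=\sum E_{1,n}(t)e^{iny}$ by $\int E_1(t,y+tu)\,dt=H(u)k(y)$. It has compact support in time. It solves the equation linearized at $F_0$, with incoming wave $\phi=\sum\phi_n(u)e^{iny}$, exactly when
\[\hat\phi_n(nt)=\frac{in}\kappa E_{1,n}(t)+\int_0^\infty\widehat{F_0'}(n\tau)\,E_{1,n}(t-\tau)\,d\tau.\]
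The right side is a convolution in time, so $\phi=HW$. It also vanishes before some time $t_-$ and decays exponentially. Hence the free motion of $F_0+b\phi$ is an exact solution for $t\leq t_-$, and Landau damping applies from then on.

Thus $E$ and its $y$-derivatives are $O(b)$ with rapid decay in time. The same follows for time derivatives by induction: $\partial_tE$ is $-\kappa$ times the wave of the current, and the bound on $\partial_t^jf$ in Lemma \ref{lem:pulse} uses only $j$ time derivatives of $E$. By that lemma, $E-bE_1$ satisfies the linear equation above with a Schwartz source of size $O(b^2)$. By (\ref{eq:weak}) it is itself $O(b^2)$, which gives the expansions.

The Fourier transform of the outgoing mean decays exponentially and has second derivative in $L^2$. By interpolation its first derivative decays exponentially too, and (\ref{eq:weak}) persists, so this mean is admissible. The second burst is the image of the first under $(t,y)\mapsto(-t,-y)$. It has expansions of the same form, since $k$ is odd and the outgoing wave of the first is $bH(W-kF_0')+O(b^2)$.
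\end{proof}

Put $|g|_j=\sup\jb u^j\jb v^4|g|$. Let $\cA(\delta,L)$ be the set of continuous $g(y,v)$ with the following property. There are attainable profiles of type $e$, of cost $\delta+o(1)$ and length $L+o(1)$, whose longitudinal parts $g_k$ satisfy
\[[\bar g_k]=[\bar g],\qquad|g_k-g|_j\to0\quad\text{for all }j.\]
These sets are closed under limits of the same kind. For each of their elements, $\jb u^j\jb v^4\tilde g\to0$ at infinity.

For $q=(1,q_2,q_3)\neq e$ write $s=q\cdot v$. Given a weakly continuous family $\varpi_s$ of probability measures on the circle, put
\[\varpi g=\textstyle\int g(y+\theta,v)\,d\varpi_s(\theta),\qquad\check g=g(-y,v).\]
When $q$ is near $(1,1,0)$ we reserve a slab $s\approx S$, for any chosen $S$, for adjusting marginals. Let $\chi_0\in C_c^\infty(-1,1)$ have integral 1, and put $\chi=q_2\chi_0(s-S)\chi_0(v_3)$, so that $[\chi]=1$. Let $\beta(s)\in[0,1]$ be smooth, equal to 0 for $|s-S|\leq2$ and to 1 for $|s-S|\geq3$. If $\bar F=[\bar g]$ we define
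\begin{equation}\label{eq:proj}
\cP_Fg=\bar g+\beta\tilde g+D\chi,\qquad D=\tilde F-[\beta\tilde g].
\end{equation}
This has marginal $F$. We call $D$ the \emph{defect}, and write $\delta^+=\delta+C(1+L)^6\|D\|$, where $C$ depends only on $S$ and $\chi_0$.

\begin{lemma}\label{lem:round}
Let $G$ be attainable, of type $e$, with cost $\delta$, length $L$ and longitudinal part $g$.
\begin{enumerate}
\item[(a)] For any $q$ and $\varpi$ we have $\varpi g\in\cA(\delta,L)$.
\item[(b)] For $q=(1,1,0)$ and $F=[\bar g]$ we have $\cP_F\varpi g\in\cA(\delta^+,L)$.
\item[(c)] Let $q=(1,1,0)$ and $[\tilde g]=0$. For a burst of length $\ell$ with $\bar F=[\bar g]$, we have $(\cP_F\varpi\check g)\circ\Psi^{-1}\in\cA(\delta^+,L+\ell)$.
\item[(d)] Suppose $G$ has finitely many modes. Let $e'$ be a lattice vector with $e'\cdot e\neq1$, such that $e$ and $e'$ span a plane containing no non-longitudinal mode of $G$. Then there are attainable profiles of type $e'$ with mean $\bar g$, cost $\delta+o(1)$ and length $L+o(1)$, whose longitudinal parts differ by $o(1)$ in $|\cdot|_0$ from functions $g(y+\theta(v),v)$ with $\theta$ linear.
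\end{enumerate}
In (b), and in (c) for the zero burst, the approximating profiles have marginal exactly $F$.
\end{lemma}

\begin{proof}
We may suppose that $G$ has finitely many modes and is referred to time 0, and that the field vanishes for $t\geq t_0$. The functions in the statement depend continuously on $q$. So we may also suppose that $q$ is parallel to a lattice vector $l$, and that the plane $\Pi$ spanned by $e$ and $q$ contains no non-longitudinal mode of $G$. In (d) we take $l=e'-e$. Put $\sigma=l\cdot x$.

We build an approximate solution depending on a large parameter $T$. \emph{Negligible} means $O(T^{-N})$ for every $N$, in every seminorm. Successive corrections in powers of $1/T$ are summed by Borel's lemma.

\medskip
(1) Let $a(\sigma,s)$ be smooth, of mean zero in $\sigma$, and compactly supported in $s$. Fourier inversion gives a pulse $E_0(t,\sigma)$ parallel to $q$ with $\int E_0(t,x+tv)\,dt=qa(\sigma,s)$. We call $E_0/T$ the \emph{kick} $(q,a)$. Its scattering map changes $x$ by $O(1/T)$ and $v$ by $qa/T+O(T^{-2})$. On a homogeneous profile it has a Schwartz residual $r=O(1/T)$, and subtracting $\cW r$ from the profile reduces this to $O(T^{-2})$. Iterating, we obtain a \emph{sustaining wave} which makes the residual negligible. It is a Schwartz function of $(\sigma,v)$ of size $O(1/T)$. The same applies with $(e,y,u)$ in place of $(q,\sigma,s)$.

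Let $\alpha=1/\sqrt2$. The field $E^a$ consists of a kick $(e,a_1)$ centred at time $T$, a kick $(q,a_2)$ centred at $(1+\alpha)T$, and the burst centred at $2T$. Except in case (c), we take $a_1=0$ and omit the burst. Each is cut off at distance $T/10$ from its centre, with negligible effect. The functions $a_1$ and $a_2$ are independent of $T$ and are chosen in (4).

\medskip
(2) Replace $\bar g$ by a function $\bar g_T=\bar g+O(1/T)$, and add the sustaining wave of the first kick. Let $g_n(v)$, $|n|\leq n_0$, be the Fourier coefficients of $g$. Referred to the time of the second kick, the longitudinal profile is then a slowly varying homogeneous term plus a sum $\sum A_\nu(v)e_\nu$. Here $\nu=(n,n')\neq0$,
\[e_\nu=e^{i(n'y-\omega Tu)},\qquad\omega=n+\alpha n',\qquad A_\nu=g_n\av_y\big(e^{in(y+a_1)-in'y}\big)+O(1/T),\]
and $\av$ denotes an average. We shall use only indices with $|n|\leq n_0$ or $n'=-n$, and for these $|\omega|$ is bounded away from zero. By tameness, the $A_\nu$ and their derivatives are $O(|\nu|^{-j}\jb u^{-j}\jb v^{-6})$ for every $j$, uniformly in $T$. All estimates on amplitudes are meant in this sense.

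Add the sustaining wave of the second kick for the homogeneous term. After that kick these two together have mean $\bar g_T+O(1/T)$, depending affinely on $\bar g_T$. We choose $\bar g_T$, order by order, so that this mean differs negligibly from $\bar g$.

The second kick takes $A(\sigma,v)e_\nu$ to $(U_\nu A)e_\nu$, where $U_\nu A=e^{i\omega a_2}A+O(1/T)$. The longitudinal part is obtained by averaging over $\sigma$. Put $m_\nu(s)=\av_\sigma e^{i\omega a_2}$.

In (b) and (c) we want $[\av_\sigma U_\nu A_\nu]$ to equal $F_\nu$, defined as the $n'$-th Fourier coefficient of $F$ if $n'=-n$, and as zero otherwise. Note that if $n'=-n$ then $e_\nu$ is just $e^{in'y}$ when referred to time $2T$. We shall have $|m_\nu|\leq\frac12$ on the support of $\chi$, so we can add to $A_\nu$ the amplitude
\begin{equation}\label{eq:aux}
B_\nu=D_\nu\,\chi\,\frac{e^{-i\omega a_2}-m_\nu^*}{1-|m_\nu|^2},\qquad D_\nu=F_\nu-[m_\nu A_\nu].
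\end{equation}
Then $\av_\sigma B_\nu=0$ and $\av_\sigma(e^{i\omega a_2}B_\nu)=D_\nu\chi$. So the longitudinal part is unchanged before the kick, and afterwards its marginal is correct up to $O(1/T)$. We iterate until the error is negligible. Together with the non-longitudinal part of $G$, this defines a solution $f^a$ of (\ref{eq:V}).

\medskip
(3) We show that the residual is $O((T+|t|)^{-N})$ for $t\geq t_0$. By Lemma \ref{lem:pulse} all derivatives of $f^a$ have polynomial bounds, so by interpolation we need only bound the residual itself.

The non-longitudinal part of $G$ has no density before the first kick. Afterwards its density is negligible by (\ref{eq:Gamma}), because it has no modes in $\Pi$ and the component of $\Gamma$ normal to $\Pi$ commutes with the equation.

For the rest, let $\tau=t-(1+\alpha)T$. If $|\tau|\leq\sqrt T$, the homogeneous term and its sustaining wave give the correct density. The terms $Ae_\nu$ give a negligible one, as each integration by parts against $e^{-i\omega Tu}$ gains $T^{-1/2}$ and loses only a power of $|\nu|$.

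If $|\tau|\geq\sqrt T$, the field is longitudinal up to a negligible error. The operators $\nabla_{v_\perp}+\tau\nabla_{x_\perp}$ commute with such an equation, so by (\ref{eq:Gamma}) the terms with nonzero frequency in $\sigma$ have negligible density. The longitudinal terms contribute through their marginal. For $\tau>0$ this is the marginal of the burst in case (c), and in the other cases it is a bounded tame family referred to time 0. For $\tau<0$ the first kick is sustained and $\tilde g$ contributes nothing. In case (c) this is because $[\tilde g]=0$, and otherwise because $G$ has no density for $t\geq t_0$.

\medskip
(4) In case (c), take $a_1=-2y$ modulo $2\pi$, except on a short arc of $y$ or for very large $u$. Then the leading term of $A_{(n,-n)}$ is as close as we wish to $g_n$. This is the echo, and it refocuses $\check g$ at time $2T$.

Next consider the distribution of $a_2(\cdot,s)$, for $s$ in a long interval. It can be made to approximate in total variation any finite mixture of point masses and uniform measures on $\RR$ with weights continuous in $s$. To see this, divide the circle into arcs, smooth the jumps, and correct the mean on a short arc. By Kronecker's theorem, the distribution of $(a_2,\alpha a_2)$ on the 2-torus can therefore approximate any continuous family of probability measures.

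Let $\theta$ have distribution $\varpi_s$, and let $\phi$ be independent and uniform. In (a) and (b) we approximate the distribution of $(0,\theta)$, and in (c) that of $(\phi,\phi+\theta)$. In (b) and (c) we give this the weight $\beta(s)$, and give the remaining weight to the uniform measure on a very long interval. Then all the $m_\nu$ are uniformly small on the support of $\chi$. In (c), averaging over $\phi$ suppresses any given finite set of indices with $n'\neq-n$, and the remaining $A_\nu$ have small sum.

It follows that the longitudinal profile after the second kick is as close as we wish to $\varpi g$, $\cP_F\varpi g$ or $\cP_F\varpi\check g$ respectively, in any given seminorm. It also follows that the $D_\nu$ are the Fourier coefficients of the defect $D$, up to errors of small sum. On the relevant indices $\omega$ is proportional to $n'$. So by (\ref{eq:aux}), $\sum B_\nu e_\nu$ is, up to a small error, $\chi$ times $D$ evaluated at a shifted value of $y$. Its norm is therefore at most $C\|D\|$ plus an arbitrarily small amount.

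In (d) take $(1+\alpha)a_2=\sigma$ modulo $2\pi$, except on a short arc or for very large $s$. This replaces $y$ by $y+\sigma=e'\cdot x$. The only modes parallel to $e'$ that arise are multiples of $e'$.

\medskip
(5) Make a negligible change so that the conditions in (2), on the homogeneous term and on the marginal, hold exactly. Then remove the density for $t\geq3T$ by a negligible wave from $\cW$. This wave has no longitudinal modes if the marginal is homogeneous. Lemma \ref{lem:shadow} now gives an exact solution on $[t_0,\infty)$ with the same final longitudinal part. At time $t_0$ it differs from the old solution by $o(1)$ in norm plus the wave $\sum B_\nu e_\nu$, carried back to that time. This wave oscillates in $v_\perp$ at frequencies at least a multiple of $T$, so it tends weakly to zero. Lemma \ref{lem:back} extends the solution back to the initial time, with the stated cost and length.
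\end{proof}

From now on $q=(1,1,0)$ in (\ref{eq:proj}), and we write $\beta$ for what was $\beta^3$.

\begin{lemma}\label{lem:moves}
Let $g\in\cA(\delta,L)$. Then $\cA(\delta,L)$ contains $g(y+\theta(v),v)$ for every continuous $\theta$, and the convolution of $g$ in $y$ with any probability measure. For a burst of length $\ell$ with $\bar F=[\bar g]$ we have $(\cP_Fg)\circ\Psi^{-1}\in\cA(\delta^+,L+\ell)$.
\end{lemma}

\begin{proof}
These operations are continuous for the seminorms, so we may suppose $g$ comes from an attainable profile. Every polynomial is a sum of functions of the form $\vartheta(q\cdot v)$ with $q_1=1$, and waves are small at infinity. So the first statement follows from Lemma \ref{lem:round}(a).

For the second, apply (b) with the translation $\Lambda s$, then (c) with the zero burst and no translation, and then (c) with the given burst and the translation $-\Lambda s$. The reflections cancel, as do the translations. By the Riemann--Lebesgue lemma the first two defects tend to zero as $\Lambda\to\infty$.
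\end{proof}

\paragraph{Rearrangement and transport}
We now show that the values of $g$ can be redistributed around each circle $v=\text{const}$ at no cost.

\begin{lemma}\label{lem:kernel}
Let $g\in\cA(\delta,L)$ with $[\bar g]$ admissible. Let $K(y,y',v)\geq0$ be continuous, with average 1 in each of $y$ and $y'$. Then $Kg=\av_{y'}\big(K(y,y',v)g(y',v)\big)$ belongs to $\cA(\delta,L)$.
\end{lemma}

\begin{proof}
We first approximate $K$ using shears of an auxiliary torus with coordinates $(y,p)$, and then realize the shears. They are either horizontal, $y\mapsto y+\theta(p,v)$, or vertical, $p\mapsto p+a(y)$.

\medskip
(1) By Birkhoff's theorem on doubly stochastic matrices, $Kg$ is approximated in any given seminorm by $\sum_\pi\mu_\pi(v)g(\pi y,v)$. Here $\pi$ runs over the permutations of $n$ equal arcs, and the $\mu_\pi$ form a partition of unity. As waves are small at infinity, we can take $\mu_{\rm id}=1$ for large $v$.

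Cut the torus into many horizontal strips, each made of two rows of $n$ cells. In one strip, consider the cyclic shifts of the two rows, and the conjugate of the upper shift by the shear raising one column by one row. These are supported in the strip. The last differs from the upper shift by a 3-cycle, and the translates of this 3-cycle generate all even permutations of the $2n$ cells. In particular the action of $\pi$ on both rows is a product of these maps.

Multiply every horizontal displacement in that product by a factor $\vartheta(v)\in[0,1]$. The result is still supported in the strip, and is the identity where $\vartheta=0$. In this way we apply $\pi$ on a proportion $\mu_\pi(v)$ of the strips, continuously in $v$, with at most $2\,n!$ exceptional strips for each $v$. This gives a finite composition $\Phi_v$ of shears such that $\av_p(g\circ\Phi_v)$ is close to $Kg$.

Finally compose with the vertical shear $a=n'y$. For large $n'$ the result is weakly close in $y$ to $\av_p(g\circ\Phi_v)$, for every $p$. Its convolution with a fixed smooth approximate identity is then uniformly close to $Kg$. The same is true if the shears in $\Phi_v$ are replaced by good continuous approximations in measure, $n'$ is chosen afterwards, and the last shear is then approximated too.

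\medskip
(2) Put $p=\Lambda u+\omega_0$, where $\Lambda$ is large and $\omega_0$ is a uniformly distributed angle. Horizontal shears are then translations as in Lemma \ref{lem:moves}.

For each vertical shear take two new independent uniform angles $\omega_1,\omega_2$. Let $\varsigma$ be a continuous function on the circle, of mean zero and equal to 1 off a short arc. Replace $a$ by
\[a(y)\varsigma(y+\omega_1)-(1-\varsigma(y))\av_{y'}\big(a(y')\varsigma(y'+\omega_1)\big).\]
This agrees with $a$ off two short arcs, and has mean zero in each of $y$ and $\omega_1$. Let $a^\sharp$ be a Fej\'er mean of it in $y$, of high degree $n_0$, cut off in $v$ beyond the support of the horizontal shears.

Use Lemma \ref{lem:burst} with $k=\sum_{n=1}^{n_0}\sin ny$ and with $H>0$ on the support of $a^\sharp$. For large $M$ there is a positive density $\varrho(\theta;v,\omega_1)$, with $\varrho-1$ linear in $a^\sharp$, such that
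\[MH(u)\av_\theta\big(k(y-\theta)\varrho\big)=-a^\sharp.\]
Define $\theta(v,\omega_1,\omega_2)$ by $\int_0^\theta\varrho=\omega_2$. Since $\av_{\omega_1}\varrho=1$, the angle $\theta$ is uniformly distributed.

Let $N$ be large and even. Apply the two bursts alternately, $N$ times in all, with $b=M/(N\Lambda)$. Translate by $\theta_i=\theta(v,\omega_1,\omega_2+2\pi i/N)$ before the $i$-th burst and by $-\theta_i$ after it. As $\Lambda\to\infty$, the $i$-th burst composes the profile with
\[p\mapsto p-(M/N)H(u)k(y-\theta_i).\]
These displacements form a Riemann sum for $a^\sharp$, uniformly in all parameters.

Consider the profile just before the $i$-th burst, averaged over all the angles. Averaging over $\omega_0$ gives the average in $p$. This is not changed by vertical shears, so it depends on $\omega_1$ and $\omega_2$ only through the translation $\theta_i$. As $\theta_i$ is uniform, the averaged wave is zero in the limit.

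To realize the averages, set the list of all the angles equal to $(\Lambda',\Lambda'^2,\dots)v_2$, with $\Lambda'$ very large. The variable $v_2$ is only a parameter for translations and scattering maps. By equidistribution, the marginal of each wave then approaches that of its average over the angles. Since also $\tilde F=O(b)$, induction shows that each of the finitely many defects tends to zero as first $\Lambda'$ and then $\Lambda$ tends to infinity. So do the added cost and length. The factors $\beta$ have an arbitrarily small effect if $S$ was chosen large beforehand, and each pair of bursts restores $[\bar g]$ exactly. Hence $Kg\in\cA(\delta,L)$.
\end{proof}

\begin{proofof}{Lemma \ref{lem:transport}}
A burst with $k=\sin$ moves particles up or down in $u$ according to their position $y$. By rearranging before each burst, we choose which values go which way.

\medskip
(1) Truncate the given profile to finitely many modes, and convolve its mean with a narrow Gaussian. Rotate $\hat e$ and $j$ slightly, so that $\hat e$ is a lattice direction to which Lemma \ref{lem:round}(d) applies. Take for $e'$ a lattice vector in this direction so long that (\ref{eq:weak}) holds. In the coordinates of type $e'$ we obtain $g\in\cA(\delta,L)$, with $\delta<\delta_0$, which is $2\eps$-close to $c$ and has $[\bar g]$ admissible.

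Choose $S$ so that $w_0=1$ within distance 1 of the set where $\beta\neq1$. Let $H_0\in C_c^\infty(-R-1,R+1)$ take values in $[0,1]$ and equal 1 on $[-R,R]$. Let $H$ be very close to $H_0$ in the Schwartz topology, with $\hat H\in C_c^\infty$. We apply the bursts of Lemma \ref{lem:burst} alternately, $N$ times in all, with $k=\sin$, $N$ even and $b=1/(2N)$. Each moves $u$ by less than $1/N$.

\medskip
(2) We describe one step, starting from $g$ and weights $w_i$. Put $a_i=\bar w_i$ and $d_i=\overline{w_i|g-\lambda_i|}$, and on $B_{R+2}$ put $m_i=\overline{w_ig}/a_i$. Assume that $a_i\geq\gamma/2$ and $m_i=\lambda_i+O(\eps)$ there; this is checked in (3). Let $\chi_1(v_\perp)$ be a bump function of integral 1 in the unit disc. Let $\iota_1=1$, $\iota_0=-1$ and $\iota_i=0$ otherwise. Define
\[s_i=4j_i(v)\sin y+\iota_iZ(y,u)\chi_1(v_\perp),\qquad\text{with $Z$ determined by}\quad\big[\textstyle\sum s_im_i\big]=bH_0W.\]
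The hypothesis on $\sum\lambda_ij_i$ gives $Z=O(\eps)$ for small $b$. So the $s_i$ are waves supported in $B_{R+2}$, with $\sum s_i=0$ and $|s_i|\leq a_i/2$. Reading $s_i/a_i$ as zero outside that ball, the kernel
\[P(y,y',v)=\sum w_i(y',v)\big(1+s_i(y,v)/a_i(v)\big)\]
is positive and has average 1 in each of $y$ and $y'$.

Define $Y(y,\phi,v)$ by $\int_0^YP\,dy'=\phi$, and put
\[g'=g(Y,v),\qquad w_i'=\frac{w_i(Y,v)(1+s_i/a_i)}{P(y,Y,v)},\qquad\text{evaluated at }\phi=ny+\Lambda v_2.\]
Up to an arbitrarily small error, $g'$ is obtained from $g$ by Lemma \ref{lem:kernel}. Indeed, let $\zeta$ be a narrow bump of mean 1 on the circle and consider the kernel $P\,\zeta(\phi-\int_0^{y'}P)$. Its average in $y'$ is 1, and its average in $y$ tends to 1 as $n\to\infty$, uniformly in $\Lambda$. Multiplying by a constant slightly less than 1 and adding a small function of $(y',v)$ makes both averages exact.

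For any continuous $\psi$, the average of $w_i'\psi(g')$ over $\phi$ is $(1+s_i/a_i)\overline{w_i\psi(g)}$. In particular, for large $n$ and $\Lambda$ the marginal $[\beta\tilde g']$ is as close as we wish to $bH_0W$. The defect for the next burst therefore satisfies
\begin{equation}\label{eq:defect}
\|D\|\leq Cb\|H-H_0\|+O(b^2).
\end{equation}
Apply the burst by Lemma \ref{lem:moves}, and take $w_i'\circ\Psi^{-1}$ as the new weights. For large $n$, averaging over $y$ also averages over $\phi$. The operator $\cP_F$ acts only where $w_0=1$, and there the factor $\beta$ does not increase the average of $|g|$. So, up to errors $O\big((b^2+\|D\|)\jb v^{-4}\big)$,
\begin{equation}\label{eq:rec}
a_i^{\rm new}=\overline{(a_i+s_i)\circ\Psi^{-1}},\qquad d_i^{\rm new}\leq\overline{\big((1+s_i/a_i)\,d_i\big)\circ\Psi^{-1}}.
\end{equation}

\medskip
(3) By (\ref{eq:defect}), the sum of these errors over $N$ steps is arbitrarily small if $H$ is close to $H_0$ and $N$ is large. The total length stays bounded, so the added cost is also arbitrarily small. It remains to estimate $a_i$ and $d_i$ after $k\leq N$ steps, with constants depending only on the $\lambda_i$, $\gamma$ and $R$.

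By (\ref{eq:rec}) the ratio $d_i/a_i$ obeys a maximum principle, so it is $O(\eps)$ on $B_{R+5-k/N}$. Outside $B_{R+2+k/N}$ the function $d_i$ has only been averaged, over distances at most 1. Hence $d_i=O(\eps\jb v^{-4})$ everywhere.

For smooth $z(v)$ of compact support, the expansion of $\Psi$ and its preservation of area give
\[\overline{z\circ\Psi^{-1}}=z+O(b^2),\qquad\overline{(z\sin y)\circ\Psi^{-1}}=\tfrac b2\,\partial_u(Hz)+O(b^2).\]
The first equation in (\ref{eq:rec}) is linear, and $\Psi$ leaves $v_\perp$ fixed. Therefore
\[a_i=c_i+\frac kN\,\partial_uj_i+\iota_iX_k(u)\chi_1(v_\perp)+O(\eps\jb v^{-4}),\]
where $X_k$ is the accumulated effect of the terms $Z$ and is supported in $|u|\leq R+2$.

We have no control on the derivatives of $Z$, but none is needed. By Lemma \ref{lem:burst}, $[\bar g]$ stays within $O(b)$ of its initial value. Also $\bar g=\sum\lambda_ia_i+O(\eps\jb v^{-4})$ and $[\sum\lambda_i\partial_uj_i]=0$. Hence $\lambda_1X_k=O(\eps)$.

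For small $\eps$ these bounds imply the assumptions made in (2), so the induction continues. After $N$ steps, $g$ is $O(\eps)$-close to $c+\partial_uj$. The same is true of any sufficiently good attainable approximation to $g$, and its cost is less than $\delta_0$.
\end{proofof}

\begin{example}
Let $M_\Sigma$ be the centred Gaussian of mass 1 and covariance matrix $\Sigma$. All its marginals are Gaussian, so it is linearly stable, and its small analytic perturbations stay near it for all time \cite{MV11}. Its symmetric decreasing rearrangement is the isotropic Gaussian with the same determinant. Theorem \ref{thm:main} therefore shows that $M_{\Sigma'}$ is accessible from $M_\Sigma$ exactly when
\[\det\Sigma'\geq\det\Sigma\qquad\text{and}\qquad\operatorname{tr}\Sigma'\leq\operatorname{tr}\Sigma.\]
If $\Sigma$ is scalar this forces $\Sigma'=\Sigma$, in agreement with the energy-momentum criterion.

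Now take $\Sigma=\operatorname{diag}(1,1,8)$. Arbitrarily near $M_\Sigma$ there start solutions whose mean ends near the Maxwellian of temperature $10/3$. Others end, without coarse-graining, near the Gaussian with covariance $\operatorname{diag}(8,1,1)$. Others again end near the Maxwellian of temperature 2, having given two fifths of their energy to an arbitrarily small fraction of the particles. In each case the electric field can be kept as small as we wish throughout.
\end{example}

\small
\begin{thebibliography}{99}
\bibitem{AS05} A.~Agrachev \& A.~Sarychev, Navier--Stokes equations: controllability by means of low modes forcing. \emph{J.\ Math.\ Fluid Mech.} {\bf 7} (2005), 108--152.
\bibitem{Ar64} V.I.~Arnold, Instability of dynamical systems with several degrees of freedom. \emph{Soviet Math.\ Dokl.} {\bf 5} (1964), 581--585.
\bibitem{Be21} J.~Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity. \emph{Tunisian J.\ Math.} {\bf 3} (2021), 121--205.
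\bibitem{BMM} J.~Bedrossian, N.~Masmoudi \& C.~Mouhot, Landau damping: paraproducts and Gevrey regularity. \emph{Ann.\ PDE} {\bf 2} (2016), Art.~4. arXiv:1311.2870.
\bibitem{Ga63} C.S.~Gardner, Bound on the energy available from a plasma. \emph{Phys.\ Fluids} {\bf 6} (1963), 839--840.
\bibitem{Gl03} O.~Glass, On the controllability of the Vlasov--Poisson system. \emph{J.\ Differential Equations} {\bf 195} (2003), 332--379.
\bibitem{GOM} R.W.~Gould, T.M.~O'Neil \& J.H.~Malmberg, Plasma wave echo. \emph{Phys.\ Rev.\ Lett.} {\bf 19} (1967), 219--222.
\bibitem{HM11} G.I.~Hagstrom \& P.J.~Morrison, On Krein-like theorems for noncanonical Hamiltonian systems with continuous spectra: application to Vlasov--Poisson. \emph{Transport Theory Statist.\ Phys.} {\bf 39} (2010), 466--501.
\bibitem{He17} P.~Helander, Available energy and ground states of collisionless plasmas. \emph{J.\ Plasma Phys.} {\bf 83} (2017). arXiv:1706.05219.
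\bibitem{HMRW} D.D.~Holm, J.E.~Marsden, T.~Ratiu \& A.~Weinstein, Nonlinear stability of fluid and plasma equilibria. \emph{Phys.\ Rep.} {\bf 123} (1985), 1--116.
\bibitem{LS98} E.~Lerman \& S.F.~Singer, Stability and persistence of relative equilibria at singular values of the moment map. \emph{Nonlinearity} {\bf 11} (1998), 1637--1649.
\bibitem{LZ11} Z.~Lin \& C.~Zeng, Small BGK waves and nonlinear Landau damping. \emph{Comm.\ Math.\ Phys.} {\bf 306} (2011), 291--331.
\bibitem{Luo} Y.~Luo, Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold. arXiv:2611.25540 (2026).
\bibitem{LB67} D.~Lynden-Bell, Statistical mechanics of violent relaxation in stellar systems. \emph{Mon.\ Not.\ R.\ Astron.\ Soc.} {\bf 136} (1967), 101--121.
\bibitem{MP86} C.~Marchioro \& M.~Pulvirenti, A note on the nonlinear stability of a spatially symmetric Vlasov--Poisson flow. \emph{Math.\ Methods Appl.\ Sci.} {\bf 8} (1986), 284--288.
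\bibitem{Mo97} J.~Montaldi, Persistence and stability of relative equilibria. \emph{Nonlinearity} {\bf 10} (1997), 449--466.
\bibitem{MRO} J.~Montaldi \& M.~Rodr\'iguez-Olmos, On the stability of Hamiltonian relative equilibria with non-trivial isotropy. \emph{Nonlinearity} {\bf 24} (2011), 2777--2783. arXiv:1011.1130.
\bibitem{MP89} P.J.~Morrison \& D.~Pfirsch, Free-energy expressions for Vlasov equilibria. \emph{Phys.\ Rev.\ A} {\bf 40} (1989), 3898--3910.
\bibitem{MV11} C.~Mouhot \& C.~Villani, On Landau damping. \emph{Acta Math.} {\bf 207} (2011), 29--201.
\bibitem{OR99} J.-P.~Ortega \& T.S.~Ratiu, Stability of Hamiltonian relative equilibria. \emph{Nonlinearity} {\bf 12} (1999), 693--720.
\bibitem{Sh99} A.~Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid. \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1999).
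\end{thebibliography}

\end{document}
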